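\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ss}{\mathcal S}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Endpoint estimates for dilation groups]
{Hardy spaces and sharp endpoint estimates for multiparameter dilation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the maximal operator and the Ricci-Stein singular integrals associated with an arbitrary $k$-parameter group of diagonal dilations of $\R^n$. We prove that their $L^p$ norms are $O((p-1)^{-k})$ as $p\to1$, whatever the dimension. For every expanding group with $k=2$ or $k=n-1$ we prove the optimal weak type $L(\log L)^{k-1}$ inequality for both kinds of operator; this includes singular integrals for the Zygmund dilations. The same method proves Zygmund's conjecture for rectangles with sides $t_1,\dots,t_{n-1},F(t_1,\dots,t_{n-1})$ in all dimensions. These results rest on estimates on weighted Hardy spaces defined by an area function. We also show that for the Zygmund dilations and $p<1$ the estimate for singular integrals fails if the Hardy space is defined by the grand maximal function.
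\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove Hardy space and endpoint inequalities for operators that are invariant under a multiparameter group of dilations. With one parameter the theory is well understood. Singular integrals are bounded on $H^p(w)$ for $0<p<\infty$ and $w\in A_\infty$, and Cruz-Uribe, Moen and Nguyen~\cite{CMN} gave a short proof based on atoms, vector-valued inequalities and extrapolation. There is also a mature product theory~\cite{CF,GS}. For general groups of diagonal dilations, Ricci and Stein~\cite{RS} proved $L^p$ estimates when $1<p<\infty$. The basic question that remains, which goes back to Zygmund, is whether the behavior of these operators near $L^1$ is determined by the number of parameters or by the dimension.

For $\sigma\in\R^n$ write $e^\sigma x=(e^{\sigma_1}x_1,\dots,e^{\sigma_n}x_n)$, and let
\[ R_\sigma=e^\sigma[-1,1]^n,\qquad
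\phi_\sigma(x)=e^{-\sigma_1-\dots-\sigma_n}\phi(e^{-\sigma}x). \]
Given $\Sigma\subset\R^n$, let $M_\Sigma f(x)$ be the supremum of the averages of $|f|$ over all translates of the rectangles $R_\sigma$, $\sigma\in\Sigma$, that contain $x$. A \emph{$k$-parameter group} is a subspace $\Sigma=\Lambda(\R^k)$, where $\Lambda=(\lambda_1,\dots,\lambda_n):\R^k\to\R^n$ is linear and injective. It is \emph{expanding} if there exists $v$ such that $\lambda_m(v)>0$ for all $m$. The Zygmund dilations of $\R^3$ are given by $\Lambda t=(t_1,t_2,t_1+t_2)$.

A \emph{Ricci-Stein operator} for the group $\Sigma$ is an operator
\begin{equation}\label{eq:T}
Tf=\sum_{j\in\Z^k}\psi^j_{\Lambda j}*f,
\end{equation}
where $\{\psi^j\}$ is bounded in the Schwartz class $\Ss$, and $\widehat{\psi^j}(\xi)=0$ whenever the forms $\{\lambda_m:\xi_m\neq0\}$ do not span the dual of $\R^k$. The series converges in $L^2$ for $f\in L^2$. Our first theorem answers the above question for the growth of the $L^p$ norms.

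\begin{theorem}\label{thm:strong}
Let $\Sigma\subset\R^n$ be any $k$-parameter group and let $T$ be a Ricci-Stein operator for $\Sigma$. Then for $1<p<\infty$,
\[ \|M_\Sigma f\|_p\le C(p')^k\|f\|_p,\qquad
\|Tf\|_p\le C\max(p,p')^k\|f\|_p. \]
The constants are independent of $p$, and the first depends only on $n$.
\end{theorem}

Second, we consider weak type inequalities. Let
\[ \Theta_d(f,\alpha)=\int_{\R^n}\frac{|f|}{\alpha}\log^d\Big(e+\frac{|f|}{\alpha}\Big)\,dx. \]

\begin{theorem}\label{thm:weak}
With $\Sigma$ and $T$ as in Theorem~\ref{thm:strong}, the inequality
\begin{equation}\label{eq:weak}
|\{M_\Sigma f>\alpha\}|+|\{|Tf|>\alpha\}|\le C\,\Theta_d(f,\alpha),
\qquad f\in L^\infty_c,\ \alpha>0,
\end{equation}
holds with $d=k$. It holds with $d=k-1$ if $\Sigma$ is expanding and either
\begin{enumerate}
\item[(i)] $k=2$, with $n$ arbitrary; or
\item[(ii)] $k\ge2$ and the $\lambda_m$ are positive multiples of at most $k+1$ forms; in particular, if $n=k+1$.
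\end{enumerate}
\end{theorem}

For every expanding group, neither the exponent $k$ in Theorem~\ref{thm:strong} nor the exponent $k-1$ in \eqref{eq:weak} can be lowered: see Section~\ref{section:examples}.

\begin{remark}
Expanding groups with $k=1$ belong to classical Calder\'on-Zygmund theory. When $k=n$ the maximal inequality is due to Jessen, Marcinkiewicz and Zygmund~\cite{JMZ}; for product singular integrals see R.~Fefferman~\cite{F}. Comparison with the product theory gives the exponents $n$ and $n-1$ in place of $k$ and $k-1$. For the Zygmund dilations, the $L\log L$ inequality for $M_\Sigma$ is due to C\'ordoba~\cite{C}. Fefferman and Pipher~\cite{FP1} proved weighted inequalities for the corresponding singular integrals and studied the growth of their $L^p$ norms; see also~\cite{HLMV}. As far as we know, the $L\log L$ inequality for $T$ is new even in this case. We do not know whether \eqref{eq:weak} holds with $d=k-1$ for every expanding group.
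\end{remark}

Our method also applies to certain nonlinear families of rectangles.

\begin{theorem}\label{thm:zygmund}
Let $n\ge3$ and let $F:(0,\infty)^{n-1}\to(0,\infty)$ be nondecreasing in each variable. Let $M_F$ be the maximal operator over all axis-parallel rectangles with sides $t_1,\dots,t_{n-1},F(t_1,\dots,t_{n-1})$. Then
\[ |\{M_Ff>\alpha\}|\le C_n\,\Theta_{n-2}(f,\alpha). \]
\end{theorem}

\begin{remark}
Zygmund conjectured that if the sides of a family of rectangles are increasing functions of $k$ parameters, then its maximal operator is of weak type $L(\log L)^{k-1}$. In this generality the conjecture is false: see Soria~\cite{So} and Rey~\cite{Rey}. C\'ordoba~\cite{C} proved Theorem~\ref{thm:zygmund} for $n=3$ by a covering argument. For related covering results in higher dimensions, see Fefferman and Pipher~\cite{FP2}. Our proof uses no covering lemma for these rectangles.
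\end{remark}

Third, we state the Hardy space estimates behind these theorems. Let $\I$ be the family of $k$-element sets $I\subset\{1,\dots,n\}$ such that the forms $\lambda_m$, $m\in I$, are linearly independent. For $s\in\R^I$, let $\sigma^I(s)$ be the unique point of $\Sigma$ whose coordinates indexed by $I$ are equal to $s$. Let $G(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$ and $\partial_I=\prod_{m\in I}\partial_m$. Define
\begin{gather}
c_I(x,s)=(\partial_IG)_{\sigma^I(s)}*f(x),\qquad
Nf(x)=\sup_{\sigma\in\Sigma}|(G*G)_\sigma*f(x)|,\label{eq:cN}\\
Sf(x)=\bigg(\sum_{I\in\I}\int_{\R^I}\frac1{|R_{\sigma^I(s)}|}
\int_{x+R_{\sigma^I(s)}}|c_I(y,s)|^2\,dy\,ds\bigg)^{1/2}.\label{eq:S}
\end{gather}
We set $\|f\|_{H^p_\Sigma(w)}=\|Sf\|_{L^p(w)}$. The classes $A_q^*$ and $A_\infty^*$ are the Muckenhoupt classes defined with respect to all axis-parallel rectangles.

\begin{theorem}\label{thm:hardy}
Let $\Sigma$ be an expanding group, $0<p<\infty$ and $w\in A^*_\infty$. Let $T$ be given by \eqref{eq:T}, where $\psi^j=\sum_{I\in\I}\partial_I^2\phi^{j,I}$ and $\{\phi^{j,I}\}$ is bounded in $\Ss$. Then for $f\in L^2$,
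\[ \|Nf\|_{L^p(w)}+\|Tf\|_{L^p(w)}\lesssim\|f\|_{H^p_\Sigma(w)}. \]
\end{theorem}

\begin{remark}
For the Zygmund dilations, weighted Hardy spaces defined by a square function were studied by Han, Li, Lin, Tan and Wu~\cite{HLLTW}. Their square function has cancellation in $x_1$ and in $(x_2,x_3)$, which corresponds to two of the three sets in $\I$. We use all of the sets in $\I$ in order to control the maximal function.
\end{remark}

In~\cite{CMN} the Hardy spaces are defined by the grand maximal function. With one parameter, and in the product setting~\cite{GS}, the maximal function and area function definitions agree. This is no longer true here. Let $\M f=\sup_\phi\sup_{\sigma\in\Sigma}|\phi_\sigma*f|$, where $\phi$ ranges over the Schwartz functions such that $(1+|x|)^{N_0}|\partial^\beta\phi(x)|\le1$ for $|\beta|\le N_0$.

\begin{theorem}\label{thm:counter}
Let $\Sigma$ be the Zygmund group, let $0<p<1$, and let $N_0$ be sufficiently large. For every integer $L\ge1$ there exist an operator $T$ as in Theorem~\ref{thm:hardy}, whose kernel is a sum of $L$ dilates of one fixed function, and a finite measure $f$ with $0<\|\M f\|_p<\infty$, such that
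\[ \|Tf\|_p\ge c\sqrt L\,\|\M f\|_p, \]
where $c>0$ is independent of $L$.
\end{theorem}

The proofs have three components. The first is the Lawrence-Varchenko decomposition of a polyhedron into cones attached to its vertices. For a fixed frequency, the parameters at which that frequency is visible form, roughly, a polyhedron whose vertices are indexed by sets in $\I$. This leads to an exact formula that writes each Gaussian average of $f$ as a signed sum of truncated singular integrals.

The second component is a vector-valued inequality for these truncated integrals. As in~\cite{CMN}, we prove it for one convenient exponent and then extrapolate. The first two components show that $Sf$ controls $Nf$, with constants that stay bounded near $p=1$.

The third component is a family of energy inequalities for positive solutions of the heat equations. They bound $Sf$ in terms of $f$ and a fractional power, or a small multiple, of $Nf$, which can then be absorbed. Each variable in which we differentiate costs at most one logarithm. By convexity, the other $n-k$ variables cost nothing.

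Section~\ref{section:prelim} contains preliminary results and the polyhedral decomposition. We prove the vector-valued inequality in Section~\ref{section:vv}, Theorem~\ref{thm:hardy} in Section~\ref{section:hardy}, and the energy inequalities in Section~\ref{section:energy}. Theorems~\ref{thm:strong}, \ref{thm:weak} and~\ref{thm:zygmund} are proved in Section~\ref{section:endpoint}. In Section~\ref{section:examples} we prove sharpness and Theorem~\ref{thm:counter}.

We write $\one[\,\cdot\,]$ for the indicator of a condition, $b_I=(b_m)_{m\in I}$, and $|b|_1=\sum|b_m|$. Inequalities between vectors are coordinatewise. The Fourier transform is normalized so that $\widehat G(\xi)=e^{-|\xi|^2/2}$. The notation $X\lesssim Y$ means $X\le CY$ with a constant that may depend on the fixed parameters. In Sections~\ref{section:energy} and~\ref{section:endpoint} the constants do not depend on $p$.

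\section{Preliminaries}\label{section:prelim}

We begin with weights. For $1<q<\infty$, $w\in A_q^*$ if
\[ \sup_R\Big(\frac1{|R|}\int_Rw\Big)\Big(\frac1{|R|}\int_Rw^{1-q'}\Big)^{q-1}<\infty, \]
where $R$ ranges over all axis-parallel rectangles. These classes increase with $q$, and their union is $A^*_\infty$. Let $M_*$ be the composition of the $n$ one-dimensional maximal operators in the coordinate directions. We will use three known facts, in which the constants depend on $w$ only through its $A_q^*$ constant.

\begin{enumerate}
\item[(W1)] A weight $w\in A_q^*$ is uniformly in $A_q(\R)$ on almost every line parallel to a coordinate axis. Hence $M_*$ is bounded on $L^q(w)$. See~\cite[Chapter~IV]{GR}.
\item[(W2)] If a family of pairs $(g,h)$ of non-negative functions satisfies $\|g\|_{L^2(w)}\lesssim\|h\|_{L^2(w)}$ for all $w\in A_2^*$, then $\|g\|_{L^q(w)}\lesssim\|h\|_{L^q(w)}$ for all $1<q<\infty$ and $w\in A_q^*$. See~\cite[Chapter~3]{CMP}.
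\item[(W3)] Fix $\omega\in\Ss(\R)$ such that $\widehat\omega$ has compact support and equals $1$ near $0$. Let $P^m_z$ be convolution in $x_m$ with $\omega_z=e^{-z}\omega(e^{-z}\cdot)$. For $J\subset\{1,\dots,n\}$ and $j\in\Z^J$, let $\Delta_j=\prod_{m\in J}(P^m_{j_m}-P^m_{j_m+1})$. Then for $g\in L^2$ and $w\in A_2^*$,
\[ \|g\|^2_{L^2(w)}\lesssim\sum_{j\in\Z^J}\|\Delta_jg\|^2_{L^2(w)}. \]
This is the weighted Littlewood-Paley inequality~\cite{K}, applied in one variable at a time.
\end{enumerate}

We next record the form of the cancellation condition that we need.

\begin{lemma}\label{lem:cancel}
If $T$ is a Ricci-Stein operator, then $\psi^j=\sum_{I\in\I}\partial_I\phi^{j,I}$, where $\{\phi^{j,I}\}$ is bounded in $\Ss$.
\end{lemma}

\begin{proof}
Let $Z_mh(\xi)=e^{-\xi_m^2}h(\xi)|_{\xi_m=0}$, where only $h$ is evaluated at $\xi_m=0$. These are commuting continuous operators on $\Ss$, and
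\[ \widehat{\psi^j}=\sum_{J\subset\{1,\dots,n\}}\ \prod_{m\in J}(1-Z_m)\prod_{m\notin J}Z_m\widehat{\psi^j}. \]
If $J$ contains no element of $\I$, the corresponding term is zero by the cancellation condition. If $J\supset I\in\I$, the term vanishes on each hyperplane $\xi_m=0$, $m\in I$. It is therefore the product of $\prod_{m\in I}\xi_m$ and a Schwartz function with controlled seminorms.
\end{proof}

Lemma~\ref{lem:cancel} implies that $\sum_j|\widehat{\psi^j}(e^{\Lambda j}\xi)|$ is bounded. This gives the $L^2$ convergence of \eqref{eq:T}, and it justifies the rearrangements of this series made below.

\medskip

To treat groups and the rectangles of Theorem~\ref{thm:zygmund} together, we make a definition. A set $\Sigma\subset\R^n$ is an \emph{admissible surface of dimension $k$} if there is a family $\I$ of $k$-element subsets of $\{1,\dots,n\}$, each with a partition $I=I^+\cup I^-$, with the following properties. First, for each $I\in\I$, $\Sigma$ is the image of a smooth map $\sigma^I:\R^I\to\R^n$ with $\sigma^I(s)_I=s$. Second, for every $\sigma\in\Sigma$ and almost every $b\in\R^n$,
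\begin{equation}\label{eq:vertex}
\one[\sigma\le b]=\sum_{I\in\I}(-1)^{|I^-|}\,\one[\sigma^I(b_I)\le b]\,\one[b_I\in O_I(\sigma)],
\end{equation}
where $O_I(\sigma)$ is the orthant
\[ \{s\in\R^I: s_m\ge\sigma_m\text{ for }m\in I^+,\ s_m<\sigma_m\text{ for }m\in I^-\}. \]
Definitions \eqref{eq:cN} and \eqref{eq:S} make sense for any admissible surface.

We will use the following theorem of Lawrence~\cite{L} and Varchenko~\cite{V}; see~\cite{BHS} for an exposition. Let $P=\{t\in\R^k:\ell_i(t)\le b_i\text{ for all }i\}$ be a bounded polyhedron such that exactly $k$ of the inequalities are equalities at each vertex. Let $\nu$ be a linear form. At each vertex $v$ write $\nu=\sum\gamma_i\ell_i$ in terms of these $k$ forms, and suppose that no $\gamma_i$ is zero. Then
\begin{equation}\label{eq:LV}
\one_P=\sum_v(-1)^{\#\{i:\gamma_i<0\}}\one_{C_v},
\end{equation}
where $C_v$ is defined by $\ell_i\le b_i$ if $\gamma_i>0$ and $\ell_i>b_i$ if $\gamma_i<0$. Note that $\nu\le\nu(v)$ on $C_v$.

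\begin{lemma}\label{lem:group}
Every $k$-parameter group is an admissible surface of dimension $k$, with $\I$ as defined in the introduction.
\end{lemma}

\begin{proof}
Let $\lambda_0=-\sum_{m=1}^n\lambda_m$. Choose $\nu=\sum_{m=1}^n\beta_m\lambda_m$, with all $\beta_m\ge1$, that is not in the span of fewer than $k$ of the forms $\lambda_0,\dots,\lambda_n$. For $I\in\I$, let $I^-$ be the set of indices with negative coefficient when $\nu$ is expanded in the basis $\{\lambda_m\}_{m\in I}$.

For almost every $(b_0,b)\in\R^{n+1}$, the polyhedron $\{t:\lambda_m(t)\le b_m,\ 0\le m\le n\}$ is empty or satisfies the hypotheses of \eqref{eq:LV}. Fix $b$ and $\sigma=\Lambda t$, and take $b_0$ large. Then $t$ is in the polyhedron if and only if $\sigma\le b$. The vertices at which $\lambda_0<b_0$ correspond exactly to the sets $I\in\I$ with $\sigma^I(b_I)\le b$. At any other vertex $v$,
\[ \nu(v)=\sum_{m=1}^n\beta_mb_m-\sum_{m=1}^n\beta_m(b_m-\lambda_m(v))
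\le\sum_{m=1}^n(\beta_m-1)b_m-b_0<\nu(t), \]
so $t\notin C_v$. Thus \eqref{eq:LV}, evaluated at $t$, is \eqref{eq:vertex}.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $n=k+1$ and let $\varphi:\R^k\to\R$ be smooth, with $\inf\partial_m\varphi>0$ for each $m$. Then the graph of $\varphi$ is an admissible surface of dimension $k$, with $\I$ the family of all $k$-element sets.
\end{lemma}

\begin{proof}
Let $I_i=\{1,\dots,n\}\setminus\{i\}$. The maps $\sigma^{I_i}$ exist because $\varphi$ is an increasing diffeomorphism of $\R$ in each variable. Let $I_n^-=\emptyset$, and let $I_i^-=\{1,\dots,i-1\}$ for $i\le k$. Write $b=(b',b_n)$ and $\chi_m=\one[\sigma_m\le b_m]$.

If $\varphi(b')<b_n$, then $\sigma^I(b_I)\le b$ only for $I=I_n$. Moreover, $\chi_1\cdots\chi_k=1$ implies $\chi_n=1$, so \eqref{eq:vertex} holds.

If $\varphi(b')>b_n$, then $\sigma^I(b_I)\le b$ exactly for $I=I_1,\dots,I_k$. By monotonicity, $\chi_n\prod_{m\le k}(\chi_m-1)=0$. We therefore get \eqref{eq:vertex} if we multiply by $\chi_n$ the telescoping identity
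\[ \prod_{m\le k}\chi_m-\prod_{m\le k}(\chi_m-1)
=\sum_{i=1}^k\ \prod_{m<i}(\chi_m-1)\prod_{i<m\le k}\chi_m. \qedhere \]
\end{proof}

\section{A vector-valued inequality}\label{section:vv}

In this section fix $I\subset\{1,\dots,n\}$, a continuous map $\sigma:\R^I\to\R^n$ with $\sigma(s)_I=s$, and a measurable family $\{\vartheta^s\}_{s\in\R^I}$ that is bounded in $\Ss$. For $c\in L^2(\R^n\times\R^I)$ write $c_s=c(\cdot,s)$, and define
\begin{gather*}
A_s(x)=\bigg(\frac1{|R_{\sigma(s)}|}\int_{x+R_{\sigma(s)}}|c_s|^2\bigg)^{1/2},\qquad
\A c=\bigg(\int_{\R^I}A_s^2\,ds\bigg)^{1/2},\\
\Pi c=\sup_B\bigg|\int_B(\partial_I\vartheta^s)_{\sigma(s)}*c_s\,ds\bigg|,
\end{gather*}
where the supremum is over bounded axis-parallel boxes $B\subset\R^I$.

\begin{lemma}\label{lem:vv}
Let $1<q<\infty$, $0<\eta<q$ and $w\in A_q^*$. Then for all $\alpha>0$,
\[ w(\{\Pi c>\alpha\})\lesssim\int_{\R^n}
\min\Big(\Big(\frac{\A c}\alpha\Big)^\eta,\Big(\frac{\A c}\alpha\Big)^q\Big)w\,dx. \]
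The constant is independent of the map $\sigma$.
\end{lemma}

The proof combines a Cotlar-type argument with the splitting into good and bad rectangles used by Chang and Fefferman~\cite{CF}.

\begin{proof}
\emph{Step 1.} Suppose that $|(\partial^\beta\vartheta^s)_{\sigma(s)}*c_s|\le h_s$ for all $s$ and all $\beta\in\{0,1,2\}^I$. We claim that for $w\in A_2^*$,
\begin{equation}\label{eq:L2}
\|\Pi c\|^2_{L^2(w)}\lesssim\int_{\R^I}\|h_s\|^2_{L^2(w)}\,ds.
\end{equation}
By monotone convergence we may assume that $c_s=0$ for $s$ outside a bounded set. Since a box is a signed sum of orthants $\{s>z\}$, it suffices to estimate the supremum over these orthants.

Let $\zeta(x)=\one[x\ge0]-\int_{-\infty}^x\omega$, a bounded, rapidly decreasing function. Write $*_m$ for convolution in $x_m$. For $\vartheta\in\Ss$ and $z\in\R$, integration by parts gives
\begin{equation}\label{eq:parts}
\begin{split}
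P^m_z(\partial_m\vartheta)_\sigma&=e^{\sigma_m-z}(\omega')_z*_m\vartheta_\sigma,\\
(1-P^m_z)(\partial_m\vartheta)_\sigma&=e^{z-\sigma_m}\zeta_z*_m(\partial_m^2\vartheta)_\sigma.
\end{split}
\end{equation}
For each $m\in I$ we have the operator identity
\[ \one[s_m>z_m]=P^m_{z_m}+\one[s_m>z_m](1-P^m_{z_m})-\one[s_m\le z_m]P^m_{z_m}. \]
Multiply these identities together. The integral over $\{s>z\}$ becomes a sum of terms indexed by the partitions $I=J\cup J_+\cup J_-$, according to which of the three summands is chosen. Write $s=(s_J,s')$, $z=(z_J,z')$, and let
\[ g_{s'}=\int_{\R^J}(\partial_J\partial^2_{J_+}\vartheta^s)_{\sigma(s)}*c_s\,ds_J. \]
The one-dimensional convolutions in \eqref{eq:parts} do not depend on $s$. Hence the term corresponding to this partition is bounded, uniformly in $z$, by a multiple of
\[ M_*\bigg(\int e^{-|s'-z'|_1}|g_{s'}|\,ds'\bigg)
\lesssim M_*\bigg(\Big(\int|g_{s'}|^2\,ds'\Big)^{1/2}\bigg). \]
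For $j\in\Z^J$, apply \eqref{eq:parts} again in each variable $m\in J$, using the first identity if $s_m\le j_m$ and the second otherwise. This gives
\[ |\Delta_jg_{s'}|\lesssim\int_{\R^J}e^{-|s_J-j|_1}M_*h_s\,ds_J. \]
By (W3), the Cauchy-Schwarz inequality and (W1), $\|g_{s'}\|^2_{L^2(w)}\lesssim\int\|h_s\|^2_{L^2(w)}\,ds_J$. Integrating in $s'$ and using (W1) once more, we obtain \eqref{eq:L2}.

\medskip

\emph{Step 2.} Suppose that each $\vartheta^s$ is supported in $[-\tau,\tau]^n$, $\tau\ge1$, and that $|\partial^\beta\vartheta^s|\le1$ for $\beta\in\{0,1,2\}^I$. We will show that
\begin{equation}\label{eq:compact}
w(\{\Pi c>\alpha\})\lesssim\tau^{nq}\int_{\R^n}\min(\A c/\alpha,1)^qw\,dx.
\end{equation}
Let $\Omega=\{\A c>\alpha\}$. For each $s$, partition $\R^n$ into the rectangles $Q=e^{\sigma(s)}(i+[0,1)^n)$, $i\in\Z^n$. Call $Q$ good if $|Q\cap\Omega|\le|Q|/2$, and bad otherwise. Let $c'_s$ be the restriction of $c_s$ to the good rectangles.

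If $x+\tau R_{\sigma(s)}$ meets a bad rectangle, then $M_*\one_\Omega(x)\gtrsim\tau^{-n}$. Hence, by (W1), $\Pi c=\Pi c'$ outside a set of $w$-measure $O(\tau^{nq}w(\Omega))$.

For every $x\in Q$ the average of $|c_s|$ over $Q$ is at most $2^nA_s(x)$. If $Q$ is good, it follows that $\int_Q|c_s|\le2^{n+1}\int_{Q\setminus\Omega}A_s$. Thus Step~1 applies to $c'$ with $h_s=C\tau^nM_*(A_s\one_{\Omega^c})$. By \eqref{eq:L2} and (W1),
\[ \|\Pi c'\|_{L^2(w)}\lesssim\tau^n\|\one_{\Omega^c}\A c\|_{L^2(w)},\qquad w\in A_2^*. \]
Since $c'$ and $\Omega$ do not depend on the weight, (W2) gives the same inequality in $L^q(w)$ for $w\in A_q^*$. Chebyshev's inequality now yields \eqref{eq:compact}.

\medskip

\emph{Step 3.} In general, fix $D>nq/\eta$. Using a smooth partition of unity, write $\vartheta^s=C_0\sum_{r\ge0}2^{-(D+1)r}\vartheta^{s,r}$, where $\vartheta^{s,r}$ satisfies the hypotheses of Step~2 with $\tau=2^r$. Let $\Pi_r$ be the corresponding operators. If $\Pi c(x)>2C_0\alpha$, then $\Pi_rc(x)>2^{Dr}\alpha$ for some $r$. For $y\ge0$,
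\[ \sum_{r\ge0}2^{nqr}\min(2^{-Dr}y,1)^q\le\min(y^\eta,y^q)\sum_{r\ge0}2^{(nq-D\eta)r}, \]
and so the lemma follows from \eqref{eq:compact}.
\end{proof}

\section{Hardy space estimates}\label{section:hardy}

We say that a Ricci-Stein operator is \emph{elementary} if for some $I\in\I$ we have $\psi^j=\partial_I^2\phi^j$, where $\{\phi^j\}$ is bounded in $\Ss$ and the functions $\widehat{\phi^j}$ are supported in a fixed compact set.

\begin{proposition}\label{prop:control}
Let $\Sigma$ be an admissible surface, let $f\in L^2$, and let $q$, $\eta$ and $w$ be as in Lemma~\ref{lem:vv}. Then $g=Nf$ satisfies
\begin{equation}\label{eq:control}
w(\{g>\alpha\})\lesssim\int_{\R^n}
\min\Big(\Big(\frac{Sf}\alpha\Big)^\eta,\Big(\frac{Sf}\alpha\Big)^q\Big)w\,dx,
\end{equation}
with a constant independent of $\Sigma$. If $\Sigma$ is a group and $T$ is elementary, then \eqref{eq:control} also holds for $g=|Tf|$, with a constant that depends on $\Lambda$ and on the bounds for $\{\phi^j\}$.
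\end{proposition}

\begin{proof}
By Plancherel's theorem, $c_I\in L^2(\R^n\times\R^I)$. Fix $\xi$ with no coordinate equal to zero. Let $b_1,\dots,b_n$ be independent random variables such that $b_m\ge z$ with probability $\exp(-e^{2z}\xi_m^2)$. The density of $b_m$ is $2e^{2z}\xi_m^2\exp(-e^{2z}\xi_m^2)$. Take expectations in \eqref{eq:vertex}, conditioning on $b_I=s$ in the term indexed by $I$. We get
\[ e^{-|e^\sigma\xi|^2}=2^k\sum_{I\in\I}(-1)^{|I^-|}\int_{O_I(\sigma)}
\prod_{m\in I}(e^{s_m}\xi_m)^2\;e^{-|e^{\sigma^I(s)}\xi|^2}\,ds. \]
The integrands are non-negative, and each integral is at most $2^{-k}$. If we multiply by $\widehat f$, we obtain the reproducing formula
\begin{equation}\label{eq:repro}
(G*G)_\sigma*f=(-2)^k\sum_{I\in\I}(-1)^{|I^-|}\int_{O_I(\sigma)}
(\partial_IG)_{\sigma^I(s)}*c_I(\cdot,s)\,ds.
\end{equation}
Here each integral is the $L^2$ limit of integrals over bounded boxes. The supremum defining $Nf$ can be taken over a countable set of $\sigma$. Therefore, $Nf\le2^k\sum_I\Pi_Ic_I$ almost everywhere, where $\Pi_I$ is the operator of Section~\ref{section:vv} for the map $\sigma^I$ and $\vartheta^s=G$. Since $\A c_I\le Sf$, Lemma~\ref{lem:vv} gives \eqref{eq:control}.

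Now let $T$ be elementary. By the $L^2$ convergence of \eqref{eq:T}, we may assume that only finitely many $\psi^j$ are nonzero. For $t\in j+[0,1)^k$ let $\widetilde\psi^t=(\psi^j)_{\Lambda(j-t)}$. Then
\[ Tf=\int_{\R^k}\widetilde\psi^t_{\Lambda t}*f\,dt. \]
We have $\widetilde\psi^t=\partial_I^2\widetilde\phi^t$, where the Fourier transforms of the $\widetilde\phi^t$ are bounded in $\Ss$ and supported in a fixed compact set. Dividing them by $\widehat G$, we can write $\widetilde\psi^t=\partial_I\vartheta^t*\partial_IG$, with $\{\vartheta^t\}$ bounded in $\Ss$. After the linear change of variables $s=(\Lambda t)_I$, we see that $|Tf|\lesssim\Pi c_I$, and Lemma~\ref{lem:vv} applies again.
\end{proof}

If we multiply \eqref{eq:control} by $p\alpha^{p-1}$ and integrate, we get
\begin{equation}\label{eq:Lp}
\|g\|^p_{L^p(w)}\le C\Big(\frac p{p-\eta}+\frac p{q-p}\Big)\|Sf\|^p_{L^p(w)},\qquad\eta<p<q,
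\end{equation}
with $C$ independent of $p$.

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
Choose $\eta<p$ and $q>\max(p,1)$ such that $w\in A_q^*$. Then \eqref{eq:Lp} gives the estimate for $N$ and for elementary operators.

In general, we may assume that $\psi^j=\partial_I^2\phi^j$ for a single $I$. Since $\Sigma$ is expanding, there exists $v\in\Z^k$ with $\lambda_m(v)>0$ for all $m$. Fix $\chi_0\in C_c^\infty(\R^n)$ equal to $1$ near the origin, and for $r\ge1$ let $\chi_r(\xi)=\chi_0(e^{-r\Lambda v}\xi)-\chi_0(e^{-(r-1)\Lambda v}\xi)$. On the support of $\chi_r$, $|\xi|$ is exponentially large in $r$. Hence, by the rapid decay of $\widehat{\phi^j}$,
\[ \widehat{\psi^j}(\xi)\chi_r(\xi)=e^{-r}\,\widehat{\partial_I^2\phi^{j,r}}(e^{-r\Lambda v}\xi), \]
where the $\widehat{\phi^{j,r}}$ are bounded in $\Ss$ and supported in a fixed compact set. If we replace the index $j$ by $j-rv$, we find that $T=\sum_{r\ge0}e^{-r}T_r$, where the $T_r$ are elementary with uniform bounds. The theorem follows by summing in $r$.
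\end{proof}

\section{Energy inequalities}\label{section:energy}

In this section $\Sigma$ is an admissible surface of dimension $k$, and $f\in C_c^\infty$ is non-negative and not identically zero. Let $U_I(x,s)=G_{\sigma^I(s)}*f(x)$.

\begin{proposition}\label{prop:energy}
For each $I\in\I$ and $1<p<2$,
\begin{equation}\label{eq:energy-p}
\iint|c_I|^2U_I^{p-2}\,dx\,ds\lesssim(p-1)^{-k}\|f\|_p^p.
\end{equation}
Further, with $d=k$,
\begin{equation}\label{eq:energy-log}
\iint_{\{U_I\le\alpha\}}|c_I|^2\,dx\,ds\lesssim\alpha^2\,\Theta_d(f,\alpha).
\end{equation}
Inequality \eqref{eq:energy-log} holds with $d=k-1$ in cases \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:weak}, and for the graphs in Lemma~\ref{lem:graph} when $k\ge2$. Except in case \textup{(i)}, the constants depend only on $n$.
\end{proposition}

Inequality \eqref{eq:energy-p} is a multiparameter form of the classical use of $\Delta(u^p)$ in Littlewood-Paley theory~\cite[Chapter~IV]{St}. The concavity condition on $\rho$ below is the one that appears in the tensorization of entropy functionals~\cite{LO}.

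We first derive the basic identities. For $a\in[0,\infty)^n$, let
\[ u(\cdot,a)=\exp\Big(\frac12\sum_ma_m\partial_m^2\Big)f, \]
so that $\partial_{a_l}u=\frac12\partial_l^2u$ for each $l$. Subscripts on $u$ will denote derivatives in $x$: $u_J=\partial_Ju$ and $u_{Jl}=\partial_l\partial_Ju$. If $a_m=e^{2\sigma^I_m(s)}$ for all $m$, then
\begin{equation}\label{eq:change}
U_I=u,\qquad|c_I|^2\,ds=2^{-k}u_I^2\,da_I.
\end{equation}

Let $\rho$ be a smooth, positive, concave function on $[0,\infty)$ with $\rho'>0$. Define $\Phi$ by $\Phi''=1/\rho$ and $\Phi(0)=\Phi'(0)=0$. For $J\ne\emptyset$ let
\[ E_J(a)=\int_{\R^n}\frac{u_J^2}{\rho(u)}\,dx,\qquad
\E_J(\rho)=\int_{(0,\infty)^J}E_J(a_J,0)\,da_J, \]
where $(a_J,0)$ means that $a_m=0$ for $m\notin J$. The functions $u$ and $u_J$ are Schwartz functions of $x$ and solve the heat equations. Hence, for every $l$, integration by parts gives
\begin{equation}\label{eq:ito}
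-\partial_{a_l}\int\Phi(u)\,dx=\frac12E_{\{l\}},\qquad
-\partial_{a_l}E_J=\int H_{J,l}\,dx,
\end{equation}
where
\begin{equation}\label{eq:H}
H_{J,l}=\frac1{\rho(u)}\Big(u_{Jl}-\frac{\rho'(u)}{\rho(u)}u_Ju_l\Big)^2
-\frac{\rho''(u)}{2\rho(u)^2}u_J^2u_l^2\ge0.
\end{equation}
Indeed, $H_{J,l}$ is one half of the Hessian form of $(y,z)\mapsto z^2/\rho(y)$ at $(u,u_J)$, applied to the vector $(u_l,u_{Jl})$.

In particular, $E_J$ is nonincreasing in every variable. By \eqref{eq:change}, for any admissible surface,
\begin{equation}\label{eq:free}
\iint\frac{|c_I|^2}{\rho(U_I)}\,dx\,ds\le2^{-k}\E_I(\rho).
\end{equation}

Let $\kappa=-\rho\rho''/(2(\rho')^2)$. Since $(X-Y)^2+\kappa Y^2\ge\frac\kappa{1+\kappa}X^2$, we have
\begin{equation}\label{eq:lower}
H_{J,l}\ge\frac{\kappa(u)}{1+\kappa(u)}\,\frac{u_{Jl}^2}{\rho(u)}.
\end{equation}
If we integrate \eqref{eq:ito} in $a_l$, we get two conclusions. First,
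\begin{equation}\label{eq:base}
\E_{\{l\}}(\rho)\le2\int\Phi(f)\,dx.
\end{equation}
Second, if $l\notin J$, then
\begin{equation}\label{eq:step}
\frac{\kappa}{(1+\kappa)\rho}\ge\frac\delta{\widetilde\rho}
\quad\text{implies}\quad
\E_{J\cup\{l\}}(\widetilde\rho)\le\delta^{-1}\E_J(\rho).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
To prove \eqref{eq:energy-p}, take $\rho(y)=(\epsilon+y)^{2-p}$. Then
\[ \frac\kappa{1+\kappa}=\frac{p-1}{3-p},\qquad\Phi(y)\le\frac{y^p}{p(p-1)}. \]
By \eqref{eq:base} and $k-1$ applications of \eqref{eq:step}, $\E_I(\rho)\lesssim(p-1)^{-k}\|f\|_p^p$. Now use \eqref{eq:free} and let $\epsilon\to0$.

To prove \eqref{eq:energy-log}, by homogeneity we may assume that $\alpha=1$. For $0\le j\le k-1$ let
\[ \rho_j(y)=z\ell^{-j},\qquad z=e^{2k}+y,\quad\ell=\log z\ge2(j+1). \]
Then
\[ \rho_j'=\ell^{-j}\Big(1-\frac j\ell\Big),\qquad
\rho_j''=-\frac jz\ell^{-j-1}\Big(1-\frac{j+1}\ell\Big). \]
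Thus $\rho_j$ is increasing and concave. For $j\ge1$ we have $\kappa\ge1/(4\ell)$, so $\kappa/(1+\kappa)\ge1/(5\ell)$. Therefore \eqref{eq:step} applies with $\rho=\rho_j$, $\widetilde\rho=\rho_{j-1}$ and $\delta=1/5$. The function $\Phi$ associated with $\rho_j$ satisfies $\Phi(y)\le y\ell^{j+1}$. Starting from $j=|J|-1$, we get
\begin{equation}\label{eq:logs}
\E_J(\rho_0)\lesssim\Theta_{|J|}(f,1),\qquad1\le|J|\le k.
\end{equation}
With $J=I$, this and \eqref{eq:free} give \eqref{eq:energy-log} for $d=k$.

To save one logarithm, from now on let
\[ \rho(y)=2+y-\frac1{1+y}. \]
This function is comparable to $\rho_0$, so \eqref{eq:logs} holds for $\rho$. Since $\rho$ is strictly concave, \eqref{eq:lower} gives
\begin{equation}\label{eq:gain}
H_{J,l}\gtrsim u_{Jl}^2\,\one[u\le1].
\end{equation}

\medskip

\emph{Case \textup{(ii)} and graphs.} We claim that each $I\in\I$ contains an index $l$ such that all the coordinates of $\sigma^I(s)$ are nondecreasing in $s_l$. For a graph, take $l=n$ if $n\in I$, and any $l$ otherwise. In case (ii), the forms that are not positive multiples of some $\lambda_m$, $m\in I$, are all positive multiples of a single form $\sum_{m\in I}\gamma_m\lambda_m$. Since $\Sigma$ is expanding, some $\gamma_l$ is positive, and this $l$ works. If there are no such forms, any $l$ works.

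Let $J=I\setminus\{l\}$ and fix $a_J$. Along the corresponding curve in $\Sigma$, parametrized by $a_l$, every coordinate of $a$ is nondecreasing. By \eqref{eq:ito} and \eqref{eq:H}, the derivative of $-E_J$ along this curve is at least $\int H_{J,l}\,dx$. Hence, integrating along the curve,
\[ \int_0^\infty\!\!\int H_{J,l}\,dx\,da_l\le E_J(a_J,0). \]
Integrate in $a_J$ and use \eqref{eq:change}, \eqref{eq:gain} and \eqref{eq:logs}. Since $|J|=k-1$, we obtain \eqref{eq:energy-log} with $d=k-1$.

\medskip

\emph{Case \textup{(i)}.} Here there may be no such monotone curve, and we use the symmetry of \eqref{eq:H} instead. Choose linear coordinates on $\R^2$ such that $\lambda_m(1,0)>0$ for all $m$, and write $\lambda_m(t)=\beta_m(t_1+\mu_mt_2)$ with $\beta_m>0$. Then $\{m,l\}\in\I$ if and only if $\mu_m\neq\mu_l$. Let $a_m=e^{2\lambda_m(t)}$, and define the non-negative functions
\[ e_m(t)=a_mE_{\{m\}}(a),\qquad h_{ml}(t)=a_ma_l\int H_{\{m\},l}\,dx. \]
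By \eqref{eq:H}, $h_{ml}=h_{lm}$.

The function $a_m$ is constant in the direction $v_m=(-\mu_m,1)$, and so by \eqref{eq:ito},
\[ \partial_{v_m}e_m=2\sum_l\beta_l(\mu_m-\mu_l)h_{ml}. \]
Multiply by $\beta_m\mu_m$, sum over $m$, and symmetrize:
\begin{equation}\label{eq:div}
\operatorname{div}\Big(\sum_m\beta_m\mu_me_mv_m\Big)
=\sum_{m,l}\beta_m\beta_l(\mu_m-\mu_l)^2h_{ml}.
\end{equation}

Next, let $v$ be any vector with $\lambda_m(v)>0$ for all $m$. By \eqref{eq:ito},
\[ -\partial_v\int\Phi(u)\,dx=\sum_m\lambda_m(v)e_m,
\qquad 0\le\int\Phi(u)\,dx\le\int\Phi(f)\,dx\lesssim\Theta_1(f,1). \]
Thus the integral of each $e_m$ along any line parallel to $v$ is $O(\Theta_1(f,1))$. Fix two linearly independent vectors $v$ of this kind, and integrate \eqref{eq:div} over a parallelogram with sides parallel to them. By the divergence theorem the result is $O(\Theta_1(f,1))$, independently of the parallelogram. Hence
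\[ \int_{\R^2}h_{ml}\,dt\lesssim\Theta_1(f,1),\qquad\{m,l\}\in\I. \]
For $I=\{m,l\}$ we have $|c_I|^2=a_ma_lu_I^2$, and $ds$ is a constant multiple of $dt$. By \eqref{eq:gain}, this proves \eqref{eq:energy-log} with $d=1$.
\end{proof}

\section{Endpoint estimates}\label{section:endpoint}

We now combine Propositions~\ref{prop:control} and~\ref{prop:energy}.

\begin{proposition}\label{prop:endpoint}
Let $\Sigma$ be an admissible surface of dimension $k$, and let $f\in C_c^\infty$ be non-negative. Let $g=Nf$, or let $g=|Tf|$, where $\Sigma$ is a group and $T$ is elementary. Then
\[ \|g\|_p\lesssim(p-1)^{-k}\|f\|_p,\qquad1<p<2. \]
Moreover, $|\{g>\alpha\}|\lesssim\Theta_d(f,\alpha)$ for each $d$ for which \eqref{eq:energy-log} holds.
\end{proposition}

\begin{proof}
We may assume that $f\ne0$. Throughout we use \eqref{eq:control} and \eqref{eq:Lp} with $w=1$, $\eta=1/2$ and $q=3$. In particular, $\|g\|_p\lesssim\|Sf\|_p$ uniformly for $1<p<2$. Since $G(z+y)\le C_1(G*G)(z)$ for $y\in[-1,1]^n$, with some $C_1\ge1$, we have
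\begin{equation}\label{eq:harnack}
U_I(y,s)\le C_1Nf(x),\qquad y\in x+R_{\sigma^I(s)}.
\end{equation}
Also, $Nf\lesssim M_*f$, so $Nf\in L^p$ for all $p>1$.

By \eqref{eq:harnack}, Fubini's theorem and \eqref{eq:energy-p},
\[ \int(Sf)^2(Nf)^{p-2}\,dx\lesssim(p-1)^{-k}\|f\|_p^p. \]
H\"older's inequality then gives
\[ \|Sf\|_p^2\lesssim(p-1)^{-k}\|f\|_p^p\,\|Nf\|_p^{2-p}<\infty. \]
Since $\|Nf\|_p\lesssim\|Sf\|_p$, it follows that $\|Sf\|^p_p\lesssim(p-1)^{-k}\|f\|_p^p$. This proves the first inequality.

For the second, let $\Theta(\alpha)=\Theta_d(f,\alpha)+\epsilon\alpha^{-2}$, where $\epsilon>0$, and define
\[ [h]=\sup_{\alpha>0}\frac{|\{h>\alpha\}|}{\Theta(\alpha)}. \]
We have $\Theta(z\alpha)\le z^{-1}\Theta(\alpha)$ for $z\ge1$, and $\Theta(z\alpha)\lesssim z^{-2}\Theta(\alpha)$ for $z\le1$. By \eqref{eq:control},
\[ |\{g>\alpha\}|\lesssim\int_0^1|\{Sf>z\alpha\}|z^2\,dz
+\int_1^\infty|\{Sf>z\alpha\}|z^{-1/2}\,dz\lesssim[Sf]\,\Theta(\alpha). \]
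Thus $[g]\lesssim[Sf]$, and in particular $[Nf]\le C_2[Sf]$.

On the other hand, let $K\ge1$. By \eqref{eq:harnack} and \eqref{eq:energy-log},
\[ \int_{\{Nf\le K\alpha\}}(Sf)^2\,dx
\le\sum_{I\in\I}\iint_{\{U_I\le C_1K\alpha\}}|c_I|^2\,dy\,ds
\lesssim K\alpha^2\Theta(\alpha). \]
Therefore $|\{Sf>\alpha\}|\le|\{Nf>K\alpha\}|+CK\Theta(\alpha)$, and so
\[ [Sf]\le K^{-1}[Nf]+CK. \]
Since $Nf\in L^2$, $[Nf]$ is finite. If we take $K=\max(1,2C_2)$, we get $[Sf]\lesssim1$, and hence $[g]\lesssim1$, uniformly in $\epsilon$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:strong} and~\ref{thm:weak}]
By splitting $f$ into non-negative functions and approximating, it suffices to consider non-negative $f\in C_c^\infty$. Then $M_\Sigma f\lesssim Nf$, and the estimates for $M_\Sigma$ follow from Lemma~\ref{lem:group} and Propositions~\ref{prop:energy} and~\ref{prop:endpoint}. For $p\ge2$ we use instead that $M_\Sigma f\le M_*f$.

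Now let $T$ be a Ricci-Stein operator. By Lemma~\ref{lem:cancel} we may assume that $\psi^j=\partial_I\phi^j$ for a single $I$. Decompose $\widehat{\psi^j}=\sum_r\widehat{\psi^{j,r}}$ using a product of one-dimensional smooth partitions of unity. For $m\in I$ we localize to $|\xi_m|\approx e^{r_m}$, $r_m\in\Z$. For $m\notin I$ we localize to $|\xi_m|\approx e^{r_m}$ if $r_m\ge1$, and to $|\xi_m|\lesssim1$ if $r_m=0$. The functions
\[ \xi\mapsto e^{|r|_1}\widehat{\psi^{j,r}}(e^r\xi) \]
are bounded in $\Ss$ and supported in a fixed compact set. Indeed, the decay for $r_m<0$ comes from the factor $\xi_m$ in $\widehat{\psi^j}$, and the decay for $r_m>0$ from the Schwartz bounds. These functions also vanish on a fixed neighborhood of each hyperplane $\xi_m=0$, $m\in I$, so they can be divided by $\prod_{m\in I}\xi_m^2$. Since diagonal dilations commute, it follows that
\[ T=\sum_re^{-|r|_1}T_r, \]
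where each $T_r$ is conjugate, by a diagonal dilation, to an elementary operator with bounds independent of $r$.

Both inequalities in Proposition~\ref{prop:endpoint} are invariant under such conjugations. The $L^p$ estimate for $1<p<2$ follows by the triangle inequality. The case $p=2$ was noted after Lemma~\ref{lem:cancel}, and the case $p>2$ follows by duality. Finally, if $C_3=\sum_re^{-|r|_1/2}$, then
\[ |\{|Tf|>C_3\alpha\}|\le\sum_r|\{|T_rf|>e^{|r|_1/2}\alpha\}|
\lesssim\sum_re^{-|r|_1/2}\,\Theta_d(f,\alpha). \]
This proves \eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zygmund}]
Let $k=n-1$. The rectangles in question are the translates of $R_{(s,\varphi_0(s))}$, $s\in\R^k$, for a nondecreasing function $\varphi_0$. By monotone convergence it suffices to prove a uniform estimate when $s$ is restricted to a finite set $Z$. If $D$ is large, the nondecreasing Lipschitz function
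\[ \varphi_1(s)=\max_{z\in Z}\Big(\varphi_0(z)-D\sum_m(z_m-s_m)_+\Big) \]
agrees with $\varphi_0$ on $Z$. Mollify $\varphi_1$ and add a small positive multiple of $s_1+\dots+s_k$. We get a function $\varphi$ as in Lemma~\ref{lem:graph} with $|\varphi-\varphi_0|\le1$ on $Z$. For $f\ge0$ the restricted maximal function is at most $C_nNf$, where $N$ is defined by the graph of $\varphi$. Propositions~\ref{prop:energy} and~\ref{prop:endpoint} now give the desired inequality with $d=k-1=n-2$ and a constant that depends only on $n$.
\end{proof}

\section{Examples}\label{section:examples}

We first show that the exponents are sharp. Let $\Sigma$ be expanding. The cone $\Gamma=\{t:\Lambda t\ge0\}$ has nonempty interior, and $\nu(t)=\sum_m\lambda_m(t)$ is comparable to $|t|$ on $\Gamma$. Choose an integer $D$ such that the boxes $B_j=e^{\Lambda j}[1,2]^n$, $j\in D\Z^k$, are disjoint. Let $\psi=\partial_1\cdots\partial_n\phi\ne0$, where $\phi\in C_c^\infty((1,2)^n)$, and let
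\[ Tf=\sum_{j\in D\Z^k\cap\Gamma}\psi_{\Lambda j}*f. \]
Fix a smooth probability density $f$ supported in a sufficiently small cube centered at the origin. For $j\in D\Z^k\cap\Gamma$, the function $\psi_{\Lambda j}*f=(\psi*f_{-\Lambda j})_{\Lambda j}$ is supported in $B_j$. Both $|Tf|$ and $M_\Sigma f$ are at least $ce^{-\nu(j)}$ on a fixed fraction of $B_j$, and $|B_j|=e^{\nu(j)}$. Hence, if $g$ is either of these functions,
\[ \|g\|_p^p\gtrsim\sum_{j\in D\Z^k\cap\Gamma}e^{-(p-1)\nu(j)}\gtrsim(p-1)^{-k},
\qquad|\{g>\alpha\}|\gtrsim\frac1\alpha\log^{k-1}\frac1\alpha, \]
for $1<p<2$ and small $\alpha$. Since $(p-1)^{-k/p}\approx(p-1)^{-k}$, this proves both claims of sharpness.

\begin{pro}
\end{pro}
\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Write $x=(x',x_3)$, and let $\phi_{s,t}$ be the $L^1$-normalized dilate of $\phi$ with scales $(s,t,st)$. Fix a nonzero $h\in\Ss(\R^2)$ with $\widehat h$ supported in $[-1,1]^2$. Let
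\[ \varepsilon=e^{-3(L+1)},\qquad\xi^j=(e^{3j},e^{3(L+1-j)}),\qquad
g(x')=h(x')\sum_{j=1}^L\pm e^{i\xi^j\cdot x'}. \]
By Khintchine's inequality we can choose the signs so that $\|g\|_p\gtrsim\sqrt L$. Let $f=g\otimes\delta_0$.

Let $\widehat\psi(\xi)=\chi(\xi_1)\chi(\xi_2)\widehat\omega(\xi_3)$, where $\chi\in C_c^\infty((1/2,2))$ equals $1$ on $[0.9,1.1]$. Let $T$ be convolution with $\sum_{j=1}^L\psi_{1/\xi^j_1,1/\xi_2^j}$. Then $Tf(x)=g(x')\,\varepsilon^{-1}\omega(x_3/\varepsilon)$, and so
\[ \|Tf\|_p\gtrsim\sqrt L\,\varepsilon^{1/p-1}. \]

It remains to show that $\|\M f\|_p\lesssim\varepsilon^{1/p-1}$. Fix an integer $D>2+2/p$, and let $N_0$ be large in terms of $D$. Given $s,t>0$, set $r=st/\varepsilon$, $y=x_3/\varepsilon$, $X_j=s\xi_1^j$ and $Y_j=t\xi^j_2$. If we take the Fourier transform in $x'$ and integrate by parts, we get
\[ |\phi_{s,t}*f(x)|\lesssim(1+|x'|)^{-D}\,\frac1{\varepsilon r}\Big(1+\frac{|y|}r\Big)^{-D}
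\sum_{j=1}^L(1+X_j+Y_j)^{-2D-1}. \]
The $X_j$ form a geometric progression and $X_jY_j=r$. Hence the sum is at most $C(1+r)^{-D}\log(2+1/r)$. Since $(1+r)(1+|y|/r)\ge1+|y|$,
\begin{align*}
|\phi_{s,t}*f(x)|&\lesssim\frac{(1+|y|)^{2-D}}{\varepsilon(1+|x'|)^{D}}\cdot\frac{r\log(2+1/r)}{(r+|y|)^2}\\
&\lesssim\frac{(1+|y|)^{2-D}}{\varepsilon(1+|x'|)^{D}}\cdot\frac{\log(2+1/|y|)}{|y|}.
\end{align*}
This bound is independent of $s$, $t$ and $\phi$. Because $p<1$, its $L^p$ quasi-norm is $C\varepsilon^{1/p-1}$, with $C$ independent of $L$.
\end{proof}

\begin{remark}
Two questions remain. The first is whether \eqref{eq:weak} holds with $d=k-1$ for expanding groups with $k\ge3$ and more than $k+1$ directions. By Proposition~\ref{prop:endpoint}, it would suffice to prove \eqref{eq:energy-log} with this exponent. The second is whether Theorem~\ref{thm:hardy} holds for weights that satisfy the $A_\infty$ condition only on the translates of the rectangles $R_\sigma$, $\sigma\in\Sigma$.
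\end{remark}

\end{document}
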